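\documentclass[reqno,12pt,letterpaper]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theo}{Theorem}
\newtheorem*{conj}{Conjecture}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ad}{Ad}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\X}{\mathcal X}
\newcommand{\K}{\mathcal K}
\newcommand{\OO}{\mathcal O}
\newcommand{\br}{\mathbf r}

\title[Full support on complex hyperbolic quotients]{Semiclassical measures on complex hyperbolic quotients have full support}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that on a compact complex hyperbolic quotient of any dimension, every semiclassical measure of Laplacian eigenfunctions charges every nonempty open subset of the cosphere bundle. This proves a conjecture of Athreya--Dyatlov--Miller, who showed that the support contains the cosphere bundle of some totally geodesic complex submanifold.

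The proof uses Beurling's gap theorem to show that a counterexample would consist of long excursions near finitely many totally geodesic submanifolds, repeating with period equal to the Ehrenfest time. This pattern is then excluded by a bound on twisted horocycle integrals.
\end{abstract}

\maketitle
\addtocounter{section}{1}

Let $(M,g)$ be a compact connected Riemannian manifold and let $u_j$ be $L^2$-normalized eigenfunctions, $-h_j^2\Delta_gu_j=u_j$, with $h_j\to0$. Along a subsequence there is a probability measure $\mu$ on the cosphere bundle $S^*M$ such that
\[
\langle\Op_{h_j}(a)u_j,u_j\rangle\to\int a\,d\mu\quad\text{for all }a\in C_c^\infty(T^*M),
\]
where $\Op_h$ is a semiclassical quantization~\cite{Zw}. Such limits are called \emph{semiclassical measures}. In negative curvature, the Quantum Unique Ergodicity conjecture of Rudnick--Sarnak~\cite{RS} predicts that $\mu$ is the Liouville measure, and in particular that $\supp\mu=S^*M$.

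Full support is known for surfaces, by the work of Dyatlov--Jin~\cite{DJ} and Dyatlov--Jin--Nonnenmacher~\cite{DJN}, which rests on the fractal uncertainty principle of Bourgain--Dyatlov~\cite{BD}. In higher dimensions the known results leave an obstruction. For complex hyperbolic quotients, Athreya--Dyatlov--Miller~\cite{ADM} proved that $\supp\mu\supset S^*\Sigma$ for some compact immersed totally geodesic complex submanifold $\Sigma$. Kim--Miller~\cite{KM} proved the analogue for real hyperbolic manifolds, using a theorem of Cohen~\cite{Co}. These results give full support when there is no proper $\Sigma$, but many quotients contain infinitely many. For quantum cat maps the corresponding obstruction does occur: Kelmer~\cite{Ke} and Kim~\cite{Ki} found semiclassical measures carried by unions of proper subtori. Nevertheless, the following was proposed in~\cite[\S1.2]{ADM}.

\begin{conj}
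On a compact complex hyperbolic quotient, every semiclassical measure has support $S^*M$.
\end{conj}

It was also left open there whether $\mu$ can be carried by finitely many sets $S^*\Sigma$ with $\Sigma\ne M$. In this paper we prove the conjecture.

\subsection{Setting and the first result}

Throughout, $M=\Gamma\backslash\mathbb{CH}^n$, where $n\ge2$ and $\Gamma\subset\mathrm{SU}(n,1)$ is a cocompact lattice acting freely. We make no assumption on arithmeticity or on totally geodesic submanifolds.

\begin{theo}\label{t:meas}
For each nonempty open set $\mathcal U\subset S^*M$ there is $c_{\mathcal U}>0$ such that $\mu(\mathcal U)\ge c_{\mathcal U}$ for all semiclassical measures $\mu$. For each nonempty open set $\Omega\subset M$ there is $c_\Omega>0$ such that $\|u\|_{L^2(\Omega)}\ge c_\Omega\|u\|_{L^2(M)}$ for all Laplacian eigenfunctions~$u$.
\end{theo}

\subsection{A semiclassical estimate}

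Theorem~\ref{t:meas} comes from a control estimate.

\begin{theo}\label{t:esti}
Let $a\in S^0_{1,0}(T^*M)$ be independent of $h$ and not identically zero on $S^*M$. Then there are $C,h_0>0$ such that for $0<h\le h_0$ and $u\in H^2(M)$
\begin{equation}\label{e:esti}
\|u\|_{L^2}\le C\|\Op_h(a)u\|_{L^2}+\frac{C\log(1/h)}h\|(-h^2\Delta_g-I)u\|_{L^2}.
\end{equation}
\end{theo}

In~\cite[\S4.3]{ADM} this was proved under the hypothesis that $\{a\neq0\}$ meets every fast unstable and every fast stable horocycle. To deduce Theorem~\ref{t:meas}, note that~\eqref{e:esti} gives $1\le C^2\int|a|^2d\mu$. For the second statement take $a\in C_c^\infty(\Omega)$, and use unique continuation for the finitely many eigenspaces with $h>h_0$.

\smallskip\noindent\textbf{Remark.}
The proof is by contradiction and gives no explicit constants. It uses that the fast direction is one-dimensional and that slow directions are present, and we make no claim about real hyperbolic manifolds or variable curvature.
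\smallskip

We take two things from~\cite{ADM}. One is the description of orbit closures. The other is the idea, originating with Dyatlov--J\'ez\'equel~\cite{DJe}, of applying an uncertainty principle in the fast direction only. It couples observations made a time $T=\frac12\log(1/h)$ apart. If~\eqref{e:esti} fails, the submanifolds which obstruct the argument of~\cite{ADM} form a finite union, and we let $Z$ be the set of frames tangent to it. We proceed as follows.
\begin{itemize}
\item An excursion of a geodesic near $Z$ has an approaching half and a receding half. The fast unstable flow immediately destroys the property of approaching, and the fast stable flow that of receding. So there are gaps in the fast direction even very close to $Z$.
\item Using these gaps and Beurling's gap theorem, we show that almost all the mass lies on long excursions, and that the pattern of halves is $T$-periodic. This is a borderline case for the uncertainty principle, similar to the Dirac comb. For very deep excursions the slow variables interfere, and we use that a real linear map of rank one cannot be cancelled by a complex linear one.
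\item To exclude the borderline case we use that changing the past of a geodesic reparametrizes its unstable horocycle by a nonlinear M\"obius map. A bounded function can correlate with only a few of the resulting exponentials.
\end{itemize}
The same nonlinearity underlies the nonlinear uncertainty principle of Cohen--Dyatlov~\cite{CD}, which Cohen--Li--Tao~\cite{CLT} use to study escape of mass on finite-area surfaces. Excursions near $Z$ resemble excursions into a cusp, so the last step is related to these papers, although we do not use their results.

\subsection{Structure of the paper}
\begin{itemize}
\item \S\ref{s:geom} describes the set $Z$ and the dynamics near it;
\item \S\ref{s:lifts} lifts a putative counterexample to $\Gamma\backslash\mathrm{SU}(n,1)$;
\item \S\ref{s:conc} proves concentration near $Z$ and periodicity;
\item \S\ref{s:end} derives a contradiction, proving Theorem~\ref{t:esti}.
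\end{itemize}

\section{Complex hyperbolic quotients}\label{s:geom}

\subsection{Unstable/stable subgroups}

Let $G=\mathrm{SU}(n,1)$ act on $\C^{n,1}$, with standard basis $e_0,\dots,e_n$ and $\langle e_0,e_0\rangle=-1$. Put $\X=\Gamma\backslash G$, with Haar measure $dq$. The map $g\mapsto(ge_0,ge_1)$ identifies $SM$ with the quotient of $\X$ by a compact group $G_0$. The null vectors $e_\pm=(e_0\pm e_1)/\sqrt2$ have orthogonal complement $\C^{n-1}$.

Put $m=2n-1$. We write points of $\R^m=\R\times\C^{n-1}$ as $x=(\sigma,z)$ or $y=(\tau,\zeta)$, with $x\cdot y=\sigma\tau+\Re\langle z,\zeta\rangle$. Define elements of $G$ by their action on $e_+$, $z'\in\C^{n-1}$, and $e_-$:
\[
\begin{array}{llll}
a_t:&e_+\mapsto e^te_+,&z'\mapsto z',&e_-\mapsto e^{-t}e_-;\\
n_u(x):&e_+\mapsto e_++z+(\frac12|z|^2+i\sigma)e_-,&z'\mapsto z'+\langle z',z\rangle e_-,&e_-\mapsto e_-;\\
n_s(y):&e_-\mapsto e_-+\zeta+(\frac12|\zeta|^2-i\tau)e_+,&z'\mapsto z'+\langle z',\zeta\rangle e_+,&e_+\mapsto e_+.
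\end{array}
\]
We scale the metric so that $q\mapsto qa_t$ lifts the unit speed geodesic flow. For a function $\phi$ on $\X$ we write
\[
\phi_t(q):=\phi(qa_t).
\]
We have
\begin{equation}\label{e:group}
\begin{gathered}
a_{-t}n_u(\sigma,z)a_t=n_u(e^{2t}\sigma,e^tz),\qquad a_{-t}n_s(\tau,\zeta)a_t=n_s(e^{-2t}\tau,e^{-t}\zeta),\\
n_u(x)n_u(x')=n_u(\sigma+\sigma'+\Im\langle z',z\rangle,\,z+z').
\end{gathered}
\end{equation}
Let $X$ generate $a_t$. Let $V_u,V_s$ generate the \emph{fast} flows $n_u(\sigma):=n_u(\sigma,0)$ and $n_s(\tau):=n_s(\tau,0)$, and let $W_u,W_s$ stand for any of the generators of the \emph{slow} coordinates $z,\zeta$. The fast flows generate a group $H\simeq\mathrm{SL}_2(\R)$, acting in the standard way in the basis $e_+,ie_-$. In particular, for $A=1+\sigma\tau>0$,
\begin{equation}\label{e:mobius}
n_s(\tau)n_u(\sigma)=n_u(\sigma/A)\,a_{\log A}\,n_s(\tau/A).
\end{equation}
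The grading of the Lie algebra by $\operatorname{ad}X$ gives
\begin{equation}\label{e:Ad}
\Ad(n_u(\sigma))V_s=V_s+\OO(\sigma)X+\OO(\sigma^2)V_u,\qquad
\Ad(n_u(\sigma))W_s=W_s+\OO(\sigma)W_u .
\end{equation}

\subsection{The exceptional set}

Let $\Sigma\subsetneq M$ be a connected compact immersed totally geodesic complex submanifold of positive dimension. Its lifts to $\mathbb{CH}^n$ form a locally finite family. Each lift is the set of negative lines in $E^\perp$ for a positive definite subspace $E\neq0$. If $\Pi_E$ is the orthogonal projection to $E$, the distance from $ge_0$ to this lift is $\operatorname{arcsinh}|\Pi_Ege_0|$. The preimage $\widehat\Sigma\subset\X$ of $S\Sigma$ consists of those $\Gamma g$ with $\Pi_Ege_\pm=0$ for one of these $E$, so it is $H$-invariant. There are countably many $\Sigma$, because a lift is determined by its stabilizer in $\Gamma$, which is finitely generated.

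We use three known results.
\begin{itemize}
\item For $q\in\X$, the closure of the image of $\{qn_u(\sigma)a_t\}_{\sigma,t\in\R}$ in $SM$ is $SM$ or some $S\Sigma$, and likewise for $n_s$~\cite[\S3.2, Theorem~3]{ADM}.
\item The closure $\overline{qH}$ is the support of an $H$-invariant ergodic probability measure~\cite{Ra}. By the Mautner phenomenon it is also ergodic for $n_u(\sigma)$.
\item If ergodic invariant probability measures $\mu_i$ of the flow $n_u(\sigma)$ converge to $\mu_\infty$, then $\supp\mu_\infty$ is an orbit of a closed subgroup of $G$, and for large $i$ there are $g_i\in G$ with $(\supp\mu_i)g_i\subset\supp\mu_\infty$~\cite[Theorem~1.1]{MS}.
\end{itemize}

\begin{prop}\label{p:Z}
Let $\K\subsetneq\X$ be closed and invariant under $G_0$ and $a_t$. Then $Z:=\{q\mid qH\subset\K\}$ is a finite, possibly empty, union of sets $\widehat\Sigma$. For $q\notin Z$, neither $qn_u(\R)$ nor $qn_s(\R)$ lies in $\K$.
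\end{prop}

\begin{proof}
If $qn_u(\R)$ or $qn_s(\R)$ lies in $\K$, the first result above gives $q\in\widehat\Sigma\subset\K$ for some $\Sigma$. This proves the last statement. It also shows that the closed set $Z$ is the union of all the sets $\widehat\Sigma_1,\widehat\Sigma_2,\dots$ contained in $\K$.

Suppose there are $q_i\in Z\setminus(\widehat\Sigma_1\cup\dots\cup\widehat\Sigma_i)$ for all $i$. Pass to a subsequence along which the measures on $\overline{q_iH}$ converge to some $\mu_\infty$, supported in $Z$. By Baire's theorem, a connected analytic submanifold of $G$ covered by countably many algebraic sets $\{\Pi_Ege_\pm=0\}$ lies in one of them. Since $\supp\mu_\infty$ has finitely many components, it lies in some $\widehat\Sigma_1\cup\dots\cup\widehat\Sigma_k$. Take a large $i\geq k$ and write $q_i=\Gamma g$. For the same reason there is one $E$, belonging to one of $\Sigma_1,\dots,\Sigma_k$, with $\Pi_Ega_tg_ie_\pm=0$ for all $t$. The geodesic $ga_te_0$ then stays at bounded distance from the lift, so $\Pi_Eg(e^te_++e^{-t}e_-)$ is bounded. Thus $\Pi_Ege_\pm=0$, contrary to the choice of $q_i$.
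\end{proof}

\subsection{Sheets and depth}\label{s:depth}

We call the subspaces $E$ belonging to the finitely many submanifolds in Proposition~\ref{p:Z} \emph{sheets}. In the spirit of the linearization method of Dani--Margulis~\cite{DM}, put
\[
w_E^\pm(g)=\Pi_Ege_\pm,\quad L_E(g)=\Pi_Eg|_{\C^{n-1}},\quad p_E^\pm=-\log|w_E^\pm|,\quad d_E=\min(p_E^+,p_E^-).
\]
We often drop the subscript $E$. The flow $n_u$ fixes $w^-$, the flow $n_s$ fixes $w^+$, and
\begin{equation}\label{e:w}
\begin{aligned}
w^+(gn_u(x))&=w^++Lz+(\tfrac12|z|^2+i\sigma)w^-,\\
w^-(gn_s(y))&=w^-+L\zeta+(\tfrac12|\zeta|^2-i\tau)w^+.
\end{aligned}
\end{equation}
Expanding vectors of $E$ in the frame $g$ gives
\begin{equation}\label{e:LL}
LL^*=I+\OO(|w^+||w^-|).
\end{equation}
By local finiteness and cocompactness, \emph{the number of sheets with $d_E(g)\ge-C$ is bounded uniformly in $g$}. We use this repeatedly.

Along an orbit, $d_E(ga_t)=\min(p^+-t,p^-+t)$ is a tent function of $t$. It rises while $p^+>p^-$, when the orbit approaches the sheet, and falls afterwards. The \emph{depth}
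\[
d:=\max\big(0,\max_Ed_E\big)
\]
is a continuous function $\X\to[0,\infty]$, and $Z=\{d=\infty\}$.

We say that an $h$-dependent Lipschitz function $\phi$ on $\X$ has \emph{order} $c\ge0$ if $\phi$, $X\phi$, $V_u\phi$, $V_s\phi$ are $\OO(1)$ and all its first derivatives are $\OO(e^c)$. Translation by a fixed element of $H$ preserves the order. Where $d_E\ge-C$, all first derivatives of $p^\pm$ are $\OO(e^{p^\pm})$ by~\eqref{e:LL}, and those along $H$ are $\OO(1+e^{p^\pm-p^\mp})$ by~\eqref{e:w}. This gives the orders of all the cutoffs below. They are built from
\[
\chi(t):=\min(1,\max(0,1+t)),
\]
which equals $1$ for $t\ge0$ and $0$ for $t\le-1$. For example, $\chi(d-c)$ has order $c$.

\section{Microlocal lifts}\label{s:lifts}

From now on we assume that Theorem~\ref{t:esti} fails, and put
\[
T:=\tfrac12\log(1/h).
\]
Along a sequence $h\to0$ we then have unit vectors $u$ with $\|\Op_h(a)u\|\to0$ and $\|(-h^2\Delta_g-I)u\|=o(h/T)$. After a spectral cutoff which changes $u$ by $o(1)$, we may assume that
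\begin{equation}\label{e:quasi}
u=\sum_kc_ku_k,\quad\sum_k|c_k|^2=1,\quad-\Delta_gu_k=(n^2+\lambda_k^2)u_k,\quad\max_k|\lambda_k-h^{-1}|=o(1/T),
\end{equation}
with $\|u_k\|=1$ and distinct $\lambda_k$. All limits are taken along this sequence.

We lift $u$ to $\X$ using representation theory, as in~\cite{Ze,SV}. The use of test vectors localized on a coadjoint orbit follows the point of view of Nelson--Venkatesh~\cite{NV}. We need test vectors of varying shapes, so we prove the required statements directly.

\subsection{Gaussian test vectors}

The spherical principal series $\pi_\lambda$ acts by $\varphi(\xi)\mapsto\varphi(g^{-1}\xi)$ on functions on the null cone with $\varphi(c\xi)=|c|^{-n+i\lambda}\varphi(\xi)$. Restricting to $\xi=n_u(x)e_+$ realizes it unitarily on $L^2(\R^m)$. With $\kappa=\kappa(x)=\frac12|z|^2+i\sigma$, direct computation gives
\begin{gather}
(a_t\varphi)(x)=e^{(n-i\lambda)t}\varphi(e^{2t}\sigma,e^tz),\label{e:act-a}\\
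(n_u(x)\varphi)(x')=\varphi(\sigma'-\sigma-\Im\langle z'-z,z\rangle,\,z'-z),\label{e:act-u}\\
\partial_\theta|_{\theta=0}\,n_s(\theta y)\varphi=(n-i\lambda)(x\cdot y)\varphi+\dot x\cdot\partial_x\varphi,\label{e:act-s}
\end{gather}
where $\dot x=(-\Im(\kappa J),\,-\kappa\zeta-Jz)$ and $J=i\kappa\tau-\langle z,\zeta\rangle$. The group $G_0$ acts by unitary rotations of $z$. The unit spherical vector is $\varphi_\lambda=C_n|1+\kappa|^{-n+i\lambda}$, with $C_n>0$.

The right translates of $u_k$ generate a copy of $\pi_{\lambda_k}$ in $L^2(\X)$. Let $\iota_k:L^2(\R^m)\to L^2(\X)$ be the equivariant isometry with $\iota_k\varphi_{\lambda_k}=u_k$. The ranges of the $\iota_k$ are orthogonal, so $\iota:=\sum c_k\iota_k$ is an isometry. It commutes exactly with $n_u(x)$, since~\eqref{e:act-u} does not involve $\lambda$.

In any dimension, let $\gamma_r$ be the positive $L^2$-normalized multiple of $e^{-|x|^2/2r^2}$. The unitary semiclassical Fourier transform satisfies $\mathcal F_h\gamma_r=\gamma_{h/r}$. For a pair of widths $\br=(r,\rho)$, define
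\[
\gamma_\br=\gamma_r(\sigma)\gamma_\rho(z),\qquad v_\br=\iota\gamma_\br,\qquad\E_\br\phi=\int_\X\phi\,|v_\br|^2\,dq .
\]
All widths used in this paper satisfy
\begin{equation}\label{e:adm}
h^{10}\le r,\rho\le h^{-10},\qquad h^{0.99}\le\rho^2/r\le h^{0.01}.
\end{equation}
For $r=\rho=\sqrt h$ we write simply $\E$, and $\PP$ for the corresponding probability measure. An $h$-dependent set is \emph{negligible} if its $\PP$-measure tends to $0$. By~\eqref{e:quasi} and~\eqref{e:act-a},
\begin{equation}\label{e:shift}
\E_{e^{-2t}r,\,e^{-t}\rho}\,\phi_t=\E_{r,\rho}\,\phi+o(|t|/T)\sup|\phi|.
\end{equation}

The next lemma says that $\E_\br\phi$ does not depend on $\br$ as long as $\phi$ varies slowly on the scales of $\br$. Put
\[
\|\phi\|_\br:=r\sup|V_u\phi|+\rho\sup|W_u\phi|+\frac hr\sup|V_s\phi|+\frac h\rho\sup|W_s\phi|.
\]

\begin{lemm}\label{l:widths}
We have $|\E_\br\phi-\E_{\br'}\phi|\le C\big(\|\phi\|_\br+\|\phi\|_{\br'}+h^{0.005}\sup|\phi|\big)$.
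\end{lemm}

\begin{proof}
Let $r_i\in\{r,\rho\}$ be the width in the coordinate $x_i$, and let $Y_i^u,Y_i^s$ be the corresponding generators. Let $\varphi$ be $\gamma_\br$ times a fixed polynomial in the $x_i/r_i$. On these scales $\kappa$ has size $r$, so~\eqref{e:act-u}, \eqref{e:act-s} and~\eqref{e:adm} give
\[
\big\|r_iY_i^u\iota\varphi+\iota(r_i\partial_i\varphi)\big\|+\Big\|\frac h{r_i}Y_i^s\iota\varphi+\iota\Big(\frac{ix_i}{r_i}\varphi\Big)\Big\|\le C\Big(\frac{\rho^2}r+\frac{hr}{\rho^2}+h\Big)\le Ch^{0.01}.
\]
Let $Q=\iota^*\phi\,\iota$, so that $\E_\br\phi=\langle Q\gamma_\br,\gamma_\br\rangle$. Since $r_i\partial_{r_i}\gamma_\br=-(x_i\partial_i+\frac12)\gamma_\br$,
\[
r_i\partial_{r_i}\langle Q\gamma_\br,\gamma_\br\rangle=\big\langle[r_i\partial_i,Q]\gamma_\br,\tfrac{x_i}{r_i}\gamma_\br\big\rangle+\big\langle[\tfrac{x_i}{r_i},Q]r_i\partial_i\gamma_\br,\gamma_\br\big\rangle .
\]
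On $L^2(\X)$ each generator $Y$ is skew-adjoint and $[Y,\phi]=Y\phi$. So the right-hand side is at most
\[
C\Big(r_i\sup|Y_i^u\phi|+\frac h{r_i}\sup|Y_i^s\phi|+h^{0.01}\sup|\phi|\Big).
\]
Integrate this along the path from $\br$ to $\br'$ which is linear in $(\log r,\log\rho)$. It has length $\OO(T)$ and stays in~\eqref{e:adm}.
\end{proof}

Together with~\eqref{e:shift}, this shows that for $\phi$ of order $c$
\begin{equation}\label{e:stat}
re^{2t}+\frac hre^{-2t}+\rho e^{c+t}+\frac h\rho e^{c-t}\to0\quad\Longrightarrow\quad\E_\br\phi_t=\E\phi+o(1).
\end{equation}
In particular $\E\phi_t=\E\phi+o(1)$ when $T/2-|t|\to\infty$ and $T-c-|t|\to\infty$. Passing to a subsequence, we assume that $\PP$ converges weakly to a measure $\nu$. It is invariant under $a_t$ and $G_0$.

\subsection{Relating the future to the past}

Observations along $n_u$ and along $n_s$ are related by a Fourier transform. For a fixed $w\in\mathcal S(\R^m)$, put $w_h=h^{-m/4}w(\cdot/\sqrt h)$ and
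\[
\mathcal V_wf(x,y)=(2\pi h)^{-m/2}\int f(x'')\,w_h(x''-x)\,e^{-i(x''-x)\cdot y/h}\,dx''.
\]
The map $\mathcal V_w$ is $\|w\|$ times an isometry.

\begin{lemm}\label{l:fourier}
The following hold with remainders measured in $L^2$ of all the variables, including $q$.

1. Let $\alpha=\sqrt h/\Lambda$ and $\beta=\sqrt h\Lambda$, where $\Lambda\to\infty$ and $h\Lambda^4\to0$. Put $f_q(x)=\gamma_\beta(x)v_{\alpha,\alpha}(qn_u(x))$ for $x\in\R^m$. Then
\begin{align*}
\mathcal F_hf_q(y)&=\gamma_\beta(y)\,v_{\beta,\beta}(qn_s(y))+o(1),\\
\mathcal V_wf_q(x,y)&=\gamma_\beta(x)\gamma_\beta(y)\,(\iota w_h)(qn_u(x)n_s(y))+o(1).
\end{align*}

2. Let $\rho^2\le\alpha\le\beta$, and put $f_q(\sigma)=\gamma_\beta(\sigma)v_{\alpha,\rho}(qn_u(\sigma))$ for $\sigma\in\R$. Then
\[
\mathcal F_hf_q(\tau)=\gamma_{h/\alpha}(\tau)\,v_{\beta,\rho}(qn_s(\tau))+\OO(\alpha/\beta+h\beta^2/\alpha^2).
\]
\end{lemm}

\begin{proof}
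1. We first compare $n_s(y)$ with a modulation. By~\eqref{e:act-s} and Duhamel's formula,
\[
\|n_s(y)\iota\varphi-\iota(e^{-ix\cdot y/h}\varphi)\|\le C\|(x\cdot y)\varphi\|+\|\dot x\cdot\partial_x\varphi\|+h^{-1}\|(\dot x\cdot y)\varphi\|.
\]
Up to powers of $1+|x|$ we have $\dot x=\OO(|x||y|)$ and $\dot x\cdot y=\OO(|x|^2|y|^2)$; the second bound uses $\Re\kappa=\frac12|z|^2$. For $y=(\tau,0)$ we have $\dot x=(\OO(|\kappa^2\tau|),\OO(|\kappa\tau||z|))$. So the right-hand side is at most
\begin{equation}\label{e:modul}
\begin{aligned}
&C(|y|+h^{-1}b^2|y|^2)&&\text{if }\varphi=b^{-m/2}w(\cdot/b),\ b\le1;\\
&C(\beta|\tau|+h^{-1}\beta^2\tau^2)&&\text{if }\varphi=\gamma_{\beta,\rho},\ \rho^2\le\beta,\ y=(\tau,0).
\end{aligned}
\end{equation}

\noindent 2. In part~1, $f$ is obtained by applying $\iota$ in the variable $x'$ to $\gamma_\beta(x)(n_u(x)\gamma_\alpha)(x')$. By~\eqref{e:act-u}, this kernel is within $\OO(\beta+\alpha/\beta)$ in $L^2$ of
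\[
\Psi(x',x)=\gamma_\beta(x')\gamma_\alpha(x'-x).
\]
Applying $\mathcal F_h$ in $x$ to $\Psi$ gives $\gamma_{h/\alpha}(y)e^{-ix'\cdot y/h}\gamma_\beta(x')$. The first formula now follows from~\eqref{e:modul}. Part~2 is proved in the same way, using that $n_u(\sigma)$ acts by an exact translation.

\noindent 3. Apply $\mathcal V_w$ to $\Psi$ in the second variable. In the integrand replace $\gamma_\beta(x')w_h(x''-x)$ by $\gamma_\beta(x)w_h(x'-x)$. By Plancherel's theorem this costs $\OO(1/\Lambda)$ in $L^2$, and the result is
\[
\gamma_\beta(x)\gamma_\beta(y)\,e^{-i(x'-x)\cdot y/h}w_h(x'-x).
\]
By~\eqref{e:act-u} and~\eqref{e:modul}, $\iota$ maps the product of the last two factors to $n_u(x)n_s(y)\iota w_h$ up to $\OO(|x|+|y|+|y|^2+h^{-1/2}|x||y|)$. Since $h^{-1/2}\beta^2\to0$, the second formula follows.
\end{proof}

Fix a function $R=R(h)\to\infty$ with $R\le\log T$; a further slowness condition is imposed in~\S\ref{s:conc}. Let $f\in L^2(\X\times\R^m)$ be the unit vector from part~1 of Lemma~\ref{l:fourier} with
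\[
\alpha=h^{3/4}e^{3R},\qquad\beta=h^{1/4}e^{-3R}.
\]
For a function $\phi$ on $\X$, let $\phi^+$ be the multiplication operator in $x$, and $\phi^-$ the semiclassical Fourier multiplier in $y$, with symbols
\[
\phi_q^+(x)=\chi(1-2h^{-1/4}|x|)\,\phi_{T/2}(qn_u(x)),\qquad\phi^-_q(y)=\chi(1-2h^{-1/4}|y|)\,\phi_{-T/2}(qn_s(y)).
\]
The cutoffs restrict to $|x|,|y|\le h^{1/4}$ and change $f$ by $o(1)$.

\begin{lemm}\label{l:calc}
1. If $\phi$ has order $T-4R$, then $\langle\phi^\pm f,f\rangle=\E\phi+o(1)$.

2. If $\phi,\psi$ are real of order $T/2-R$ and $t\ge0$ is fixed, then
\[
\langle(\phi_{-t})^+f,(\psi_t)^-f\rangle=\E[\phi_{T/2-t}\,\psi_{t-T/2}]+\OO(e^{-2t})+o(1).
\]

3. For such $\phi,\psi$ and fixed $w\in\mathcal S(\R^m)$, with $\hat w=\mathcal F_1w$,
\begin{align*}
\int\phi_{T/2}\,|\iota w_h|^2dq&=\int|w(x)|^2\,\E[\phi(\,\cdot\,n_u(-\sigma))]\,dx+o(1),\\
\int\psi_{-T/2}\,|\iota w_h|^2dq&=\int|\hat w(y)|^2\,\E[\psi(\,\cdot\,n_s(\tau))]\,dy+o(1).
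\end{align*}
\end{lemm}

\begin{proof}
Part~1 follows from Lemma~\ref{l:fourier}, invariance of $dq$, and~\eqref{e:stat}. For the other parts we claim that
\begin{equation}\label{e:husimi}
\iiint\phi_q^+(x)\psi_q^-(y)|\mathcal V_wf_q(x,y)|^2\,dx\,dy\,dq=\int\phi_{T/2}\psi_{-T/2}|\iota w_h|^2dq+o(1).
\end{equation}
All first derivatives of $\phi_{T/2}$ and $\psi_{-T/2}$ are $\OO(h^{-1/2})$. Those of $\phi_{T/2}$ along $n_s$ and of $\psi_{-T/2}$ along $n_u$ are $\OO(1)$. Moreover $n_u(x)n_s(y)=n_s(y)n_u(x)\exp\OO(|x||y|)$. So on the left we may evaluate both functions at $qn_u(x)n_s(y)$, at the cost $\OO(|x|+|y|+h^{-1/2}|x||y|)$. Now~\eqref{e:husimi} follows from Lemma~\ref{l:fourier}.

The symbols of $(\phi_{-t})^+$ and $(\psi_t)^-$ have Lipschitz constants $h^{-1/2}(\OO(e^{-2t})+o(1))$. By Plancherel's theorem, $\mathcal V_{\gamma_1}$ intertwines these operators with multiplication by their symbols, up to $\OO(e^{-2t})+o(1)$ in norm. So~\eqref{e:husimi} with $w=\gamma_1$ gives part~2.

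For part~3, put $\psi=1$ in~\eqref{e:husimi} and use $\int|\mathcal V_wf_q|^2dy=\int|f_q(x'')|^2|w_h(x''-x)|^2dx''$. By~\eqref{e:group}, for bounded $x$ and $|x''|\le h^{1/4}$,
\[
\phi_{T/2}(qn_u(x''-\sqrt hx))=\phi(qn_u(x'')a_{T/2}n_u(-\sigma))+o(1).
\]
Then part~1 gives the first formula. The second is proved in the same way on the Fourier side.
\end{proof}

Up to signs, \eqref{e:w} and Lemmas~\ref{l:widths}--\ref{l:calc} are symmetric under the exchanges $n_u\leftrightarrow n_s$, $t\leftrightarrow-t$, $p^+\leftrightarrow p^-$, $(r,\rho)\leftrightarrow(h/r,h/\rho)$, $f\leftrightarrow\mathcal F_hf$. We refer to this as \emph{reversing time}.

\subsection{The limit measure has a hole}

\begin{lemm}\label{l:hole}
We have $\supp\nu\ne\X$.
\end{lemm}

\begin{proof}
1. Fix a nonzero $\theta\in C_c^\infty(\R^{m+1})$ with $\theta\ge0$. For $U\in L^2(M)$ define
\[
\mathcal TU(q)=h^{-m/4}\int\theta(x,t)\,e^{it/\sqrt h}\,U\big(qn_u(\sqrt hx)a_{\sqrt ht}\big)\,dx\,dt.
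\]
Let $U$ be a unit eigenfunction with parameter $\lambda\in[\frac1{2h},\frac2h]$. In the representation generated by $U$, the vector $\mathcal TU$ corresponds to
\[
\varphi(x')=C_nh^{-m/4}\int\theta(x,t)\,e^{it/\sqrt h}\,e^{(-n+i\lambda)b(x';\sqrt hx,\sqrt ht)}\,dx\,dt.
\]
Here $b(x';x,t)=-t+\log|1+e^{2t}\kappa(x^{-1}x')|$, and $x^{-1}x'$ refers to the group law~\eqref{e:group}.

As a function of $(x,t)$, $b$ is a Busemann function. So its derivatives near $(0,0)$ are bounded uniformly in $x'$. Its differential $\omega(x')$ at $(0,0)$ is a unit covector, $\omega(0)=-dt$, and $\omega$ is a diffeomorphism from $\R^m$ onto the unit sphere minus $\{dt\}$. Hence $|h\lambda\omega(x')+dt|\ge c\min(1,|x'|)$, and integration by parts gives, for all $k$,
\[
|\varphi(x')|\le C_k'h^{-m/4}|1+\kappa(x')|^{-n}\big(1+h^{-1/2}\min(1,|x'|)\big)^{-k}.
\]
In particular $\|\varphi\|\le C$. Different eigenspaces have orthogonal images, so $\mathcal T$ is uniformly bounded on the span of these eigenfunctions.

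If $\lambda=h^{-1}+o(1)$, then Taylor expansion and the last bound show that $h^{m/4}\varphi(\sqrt hx')$ converges in $L^2$ to the nonzero Schwartz function
\[
w(x')=C_n\int\theta(x,t)\,e^{i|x'-x|^2/2}\,dx\,dt.
\]
Therefore $\mathcal Tu=\iota w_h+o(1)$.

\noindent 2. The number $\mathcal TU(q)$ is the inner product of $U$ with a wave packet microlocalized at a point $\varrho(q)\in S^*M$, where $\varrho:\X\to S^*M$ is continuous and onto. Choose $q_0$ with $a(\varrho(q_0))\ne0$. Choose $a'\in C_c^\infty(\{a\ne0,\ 0.9<|\xi|<1.1\})$ equal to $1$ near $\varrho(q_0)$. The elliptic estimate gives $\|\Op_h(a')u\|\to0$. Also $\Op_h(a')u$ lies in the spectral window of Step~1 modulo $\OO(h^\infty)$. Finally, $\mathcal Tu=\mathcal T\Op_h(a')u+\OO(h^\infty)$ on a fixed neighborhood of $q_0$. So $\int\phi|\iota w_h|^2dq\to0$ for fixed smooth $\phi$ supported there.

It remains to show that this integral converges to $\|w\|^2\int\phi\,d\nu$. By Lemma~\ref{l:fourier} and uniform continuity of $\phi$, it equals
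\[
\int\phi(q)\|\mathcal V_wf_q\|^2dq+o(1)=\|w\|^2\,\E_{\alpha,\alpha}\phi+o(1),
\]
and~\eqref{e:stat} finishes the proof.
\end{proof}

\section{Concentration near totally geodesic submanifolds}\label{s:conc}

We apply~\S\ref{s:geom} with $\K:=\supp\nu$. The sets $\{d>k\}$ are open and contain $Z$, so we can choose $R$ to grow slowly enough that
\begin{equation}\label{e:R}
\PP(d\ge R^2)\ge\nu(Z)-o(1).
\end{equation}

\subsection{Statement of the concentration result}

Define a cutoff to the first halves of excursions, with depth between $c$ and $c'$, by
\[
F^{c,c'}=\max_E\chi(p_E^--c)\,\chi(c'-p_E^-)\,\chi(p_E^+-p_E^-).
\]
It has order $c'$. We distinguish a shallow and a deep range:
\[
F'=F^{R,\,T/2-R},\qquad F''=F^{T/2,\,T-4R},\qquad F=\max(F',F'').
\]
The cutoffs $S',S'',S$ to second halves are defined by exchanging $p^+$ and $p^-$.

\begin{prop}\label{p:conc}
We have
\begin{equation}\label{e:conc}
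\PP(R^2\le d\le T/2-2R)\to1,\qquad\E\min(F',S')\to0.
\end{equation}
Moreover, there is $R'\to\infty$ with $R'\le R$ such that for $t_*=T/2-R'$
\begin{equation}\label{e:match}
\E[S'_{t_*}(1-S'_{-t_*})]\to0,\qquad\E[F'_{-t_*}(1-F'_{t_*})]\to0.
\end{equation}
\end{prop}

To prove this we show that the events `not in a first half at time $-T/2$' and `not in a second half at time $T/2$' exclude each other. More precisely, the first event will be a second half or a point away from $Z$, and the second a first half or a point away from $Z$. Their probabilities add up to at least $1$, which forces equality.

\subsection{Negligible sets}

\begin{lemm}\label{l:negl}
The following sets are negligible:
\begin{enumerate}
\item the set where some sheet has $c\le d_E\le c'$, provided that $R/2\le c\le c'\le0.8T$ and $c'-c=o(c)$;
\item the set $\{d\ge T-5R\}$;
\item for fixed $C$, the set where some sheet has $R/3\le d_E<\infty$ and $|p_E^+-p_E^-|\le C$.
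\end{enumerate}
\end{lemm}

\begin{proof}
1. The first set is majorized by $\phi=\max_E\chi(d_E-c)\chi(c'-d_E)$, of order $c'$. On an orbit segment of length $c/10$ only boundedly many sheets contribute to $\phi$, each for a time at most $2(c'-c+2)$. So the average of $\phi_t$ over $0\le t\le c/10$ is uniformly $o(1)$. By~\eqref{e:stat}, $\E\phi\to0$.

\noindent 2. Let $\tilde f$ be given by part~1 of Lemma~\ref{l:fourier} with $\Lambda=e^R$, and let $\phi=\chi(d-T+5R)$. This function varies slowly on the scale $e^{R-T}$. Hence~\eqref{e:stat} gives $\int\phi(q)\|\tilde f_q\|^2dq=\E\phi+o(1)$.

For $q=\Gamma g$ with $\phi(q)>0$, choose a deepest sheet and put
\begin{align*}
X_q&=\{|x|\le e^{2R-T}\colon p^+(gn_u(x))\ge T+R/2\},\\
Y_q&=\{|y|\le e^{2R-T}\colon p^-(gn_s(y))\ge T+R/2\}.
\end{align*}
Let $\xi$ be the image under $L^*$ of a unit vector, so that $|\xi|\ge\frac12$ by~\eqref{e:LL}. By~\eqref{e:w}, $\Re\langle z,\xi\rangle$ on $X_q$ and $\Re\langle\zeta,\xi\rangle$ on $Y_q$ range over intervals of length $\OO(e^{-R/2}\sqrt h)$. The Hilbert--Schmidt bound in this variable gives $\|1_{Y_q}\mathcal F_h1_{X_q}\|=\OO(e^{-R/2})$, and therefore
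\[
\|\tilde f_q\|^2\le C\|1_{X_q^c}\tilde f_q\|^2+C\|1_{Y_q^c}\mathcal F_h\tilde f_q\|^2 .
\]
Multiply by $\phi(q)$ and integrate. The region $|x|>e^{2R-T}$ contributes $o(1)$. For all other $x\notin X_q$, the point $gn_u(x)a_{T/4}$ has $d_E\in[\frac34T-6R,\frac34T+\frac12R]$. By Step~1 and~\eqref{e:stat}, with $r=\rho=e^{-T-R}$ and $t=T/4$, the first term on the right contributes $o(1)$. Reversing time handles the second term.

\noindent 3. By Step~2 we may restrict to sheets with $d_E\le T-5R$. Now argue as in Step~1, on segments of length $R/4$, with $\phi=\max_E\chi(d_E-R/3)\chi(T-5R-d_E)\chi(C-|p_E^+-p_E^-|)$.
\end{proof}

By this lemma and~\eqref{e:R}, for fixed $t$
\begin{equation}\label{e:FS}
\E\max(F,S)\ge\nu(Z)-o(1),\qquad\E|\phi_t-\phi|\to0\quad\text{for }\phi\in\{F,F',S,S'\}.
\end{equation}

\subsection{Points away from $Z$}\label{s:N}

Call an open set $J\subset\R$ \emph{long} if it contains the dilates $r_kI$ of one nonempty open interval $I$, for some sequence $r_k\to\infty$, after possibly translating $J$.

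Let $q\notin Z$ be recurrent for $a_t$ in both time directions. By Proposition~\ref{p:Z} there is a compact interval $I$, of positive length and not containing $0$, with $qn_u(I)\cap\K=\emptyset$. The same holds with $q$ replaced by $qa_t$ whenever $qa_t$ is close to $q$. Since $\K$ is invariant, \eqref{e:group} shows that $\{\sigma\mid qn_u(\sigma)\notin\K\}$ contains arbitrarily large and arbitrarily small dilates of $I$. So this set is long, and $0$ is not a density point of its complement. The same is true for $n_s$.

Fix $\varepsilon>0$. By Poincar\'e recurrence there is a compact set $\mathcal R\subset\K\setminus Z$ of such recurrent points with $\nu(\mathcal R)\ge1-\nu(Z)-\varepsilon$. For every $q\in\X$ the set $\{\sigma\mid qn_u(\sigma)\in\mathcal R\}$ contains no density points of itself, so it has measure zero. Let $\mathcal R(\delta)$ be the closed $\delta$-neighborhood of $\mathcal R$. By Dini's theorem for upper semicontinuous functions, for small $\delta$ we have $\mathcal R(2\delta)\cap Z=\emptyset$ and
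\begin{equation}\label{e:thin}
\sup_q\big|\{\sigma\in[-1,1]\colon qn_u(\sigma)\in\mathcal R(2\delta)\}\big|\le\varepsilon,
\end{equation}
and likewise for $n_s$. Fix an $h$-independent smooth function $0\le N\le1$, equal to $1$ on $\mathcal R$ and supported in $\mathcal R(\delta)$. Since $\X\setminus Z$ is invariant, for fixed $t$
\begin{equation}\label{e:N}
\E N\ge1-\nu(Z)-\varepsilon-o(1),\qquad\E|N_t-N|\le2\varepsilon+o(1).
\end{equation}

\subsection{Deep excursions}

\begin{lemm}\label{l:deep}
There is $C$ independent of $\varepsilon$ and $t$ such that for fixed $t\ge0$
\[
\|(F_t+N)^+(S-S')^-\|^2+\|(F-F')^+(S'_{-t}+N)^-\|^2\le C(e^{-2t}+\varepsilon)+o(1).
\]
\end{lemm}

\begin{proof}
We estimate the first operator in each fiber $q=\Gamma g$. The second follows by reversing time.

\noindent 1. We have $0\le S-S'\le S''$. So the symbol of $(S-S')^-$ is supported in the union of boundedly many sets
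\[
Y=\{|y|\le h^{1/4}\colon|w^-(gn_s(y))|\le e\sqrt h\,|w^+(g)|\},
\]
each associated with a sheet satisfying $h^{1/4}e^{4R-1}\le|w^+(g)|\le e$. Fix one of them and put $\xi=L^*w^+/|w^+|^2$. Then $h^{1/4}|\xi|=\OO(e^{-4R})$. Pairing~\eqref{e:w} with $w^+/|w^+|^2$, we see that on $Y$ the complex number $\langle\zeta,\xi\rangle-i\tau$ is constant up to $\OO(\sqrt h)$.

For $s\in\C$ put $\theta(s)=\sqrt h(-\Im s,\,s\xi)\in\R^m$. Then $|(y-y')\cdot\theta(s)|\le Ch|s|$ for $y,y'\in Y$. If $\mathcal F_h\varphi$ is supported in $Y$, the function $s\mapsto\varphi(x+\theta(s))$ thus has spectrum in a disc of bounded radius. Hence
\[
|\varphi(x)|^2\le C\int_\C(1+|s|)^{-3}|\varphi(x+\theta(s))|^2\,ds.
\]
Let $X_q=\{x\colon(F_t+N)^+_q(x)\ne0\}$. Integrating over $X_q$ gives
\begin{equation}\label{e:sieve}
\|1_{X_q}\varphi\|^2\le C\|\varphi\|^2\sup_x\big|\{|s|\le1\colon x+\theta(s)\in X_q\}\big|.
\end{equation}

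\noindent 2. In this supremum we may assume $|x|\le2h^{1/4}$. Put $g'=gn_u(x)a_{T/2}$ and $\xi'=h^{1/4}\xi=o(1)$. By~\eqref{e:group},
\[
gn_u(x+\theta(s))a_{T/2}=g'n_u(-\Im s+o(1),\,s\xi').
\]
By~\eqref{e:thin}, the set of $s$ for which $N\ne0$ at this point has measure at most $2\varepsilon$.

If $F_t\ne0$ at this point, then one of boundedly many sheets satisfies $w^-\neq0$ and $|w^+|\le e^{1-2t}|w^-|$ there. Pairing~\eqref{e:w} for that sheet with $w^-/|w^-|^2$ gives
\[
|c_1+c_2s-i\Im s|\le e^{1-2t}+o(1),
\]
with $c_1,c_2\in\C$ independent of $s$. We have no control over $c_2$. However, the map $s\mapsto c_2s-i\Im s=(c_2-\frac12)s+\frac12\bar s$ has norm at least $\frac12$ for every $c_2$. So these $s$ lie in a strip of width $\OO(e^{-2t})+o(1)$. Together with~\eqref{e:sieve} this proves the lemma.
\end{proof}

\subsection{Shallow excursions}

Here we use Beurling's gap theorem~\cite[Chapter~VII]{Ko}, in a dual form. We include the classical argument for the case needed.

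\begin{lemm}\label{l:beurling}
Let $I\subset\R$ be open and nonempty and let $J\subset\R$ be long. Then the sums $w_1+w_2$ with $w_1\in C_c^\infty(I)$ and $\hat w_2\in C_c^\infty(J)$ are dense in $\mathcal S(\R)$.
\end{lemm}

\begin{proof}
By the Hahn--Banach theorem we must show that a tempered distribution which vanishes on a long set, and whose Fourier transform vanishes on an interval, is zero. Mollifying on both sides, translating and modulating, we reduce to $\varphi\in\mathcal S(\R)$ which vanishes on disjoint intervals $J_k=r_kI'$, $r_k\to\infty$, and has $\hat\varphi=0$ on $[-\delta,\delta]$.

The Cauchy transform $\mathcal C(z)=\int\varphi(x)(x-z)^{-1}dx$ satisfies $|\mathcal C(z)|\le Ce^{-\delta|\Im z|}$ and is holomorphic across each $J_k$. By subharmonicity, $\log|\mathcal C|\le C-c|J_k|$ on the middle half of $J_k$. Hence $\int(1+x^2)^{-1}\log|\mathcal C(x\pm i0)|\,dx=-\infty$. A bounded holomorphic function in a half-plane with this property is zero. So $\mathcal C=0$ and $\varphi=0$.
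\end{proof}

\begin{lemm}\label{l:shallow}
For fixed $t$ we have $\E[(F'+N)_{T/2-t}\,(S'+N)_{t-T/2}]\to0$.
\end{lemm}

\begin{proof}
1. For $w\in\mathcal S(\R)$ put $\ell_q(w)=(\iota(w\otimes\gamma_1)_h)(q)$, so that $d\PP=|\ell_q(\gamma_1)|^2dq$. Let $H_k$ be the Hermite functions, and put
\[
\|w\|_*^2=\sum_k(1+k)^2|\langle w,H_k\rangle|^2,\qquad\mathcal N(q)^2=\sum_k(1+k)^{-2}|\ell_q(H_k)|^2.
\]
The norm $\|\cdot\|_*$ is continuous on $\mathcal S(\R)$. We have $|\ell_q(w)|\le\|w\|_*\mathcal N(q)$ for almost every $q$, and $\int\mathcal N^2dq\le2$.

Let $\phi,\psi\ge0$ have order $T/2-R$. Call $I\subset\R$ a \emph{gap} for $\phi$ if $\E[\phi(\cdot\,n_u(-\sigma))]\to0$ for all $\sigma\in I$. Call $J$ a gap for $\psi$ if $\E[\psi(\cdot\,n_s(\tau))]\to0$ for all $\tau\in J$. If $\supp w_1$ is a gap for $\phi$ and $\supp\hat w_2$ is a gap for $\psi$, part~3 of Lemma~\ref{l:calc} gives
\begin{equation}\label{e:gap}
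\int\phi_{T/2}\,\psi_{-T/2}\,|\ell_q(w_1+w_2)|^2\,dq\to0.
\end{equation}

\noindent 2. We must treat $\phi\in\{F'_{-t},N_{-t}\}$ and $\psi\in\{S'_t,N_t\}$, so we list their gaps. Fix $\delta>0$.

Where $F'_{-t}>0$, some sheet has $|w^+|\le e^{1+2|t|}|w^-|$ and $p^-\ge R-1-|t|$. Translation by $n_u(-\sigma)$, with $|\sigma|$ large and fixed, makes $|w^+|$ and $|w^-|$ comparable by~\eqref{e:w}. By Lemma~\ref{l:negl}(3), the complement of a bounded interval is a gap for $F'_{-t}$. The same holds for $S'_t$.

For $q\in\supp N_{-t}$ the open set $\{\sigma\mid qn_u(\sigma)\notin\K\}$ is nonempty. Each of its compact subsets is a gap for all fixed cutoffs supported close enough to $q$.

The analogous statement holds for $q\in\supp N_t$ and $J_q=\{\tau\mid qn_s(-\tau)\notin\K\}$. Here we also need $J_q$ to be long. By part~3 of Lemma~\ref{l:calc}, the law of $qa_{-T/2}$ under $\PP$ converges to an average $\nu'$ of translates of $\nu$ by $n_s(\tau)$. Both $Z$ and the set where $J_q$ is long are invariant under these translations. So by~\S\ref{s:N}, $J_q$ is long on a compact subset of $\supp N_t$ whose complement in $\supp N_t$ has $\nu'$-measure less than $\delta$.

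\noindent 3. By Step~2, Lemma~\ref{l:beurling} and compactness, there are finitely many $\phi^i,\psi^i$ and fixed Schwartz functions $w_1^i,w_2^i$, $1\le i\le k$, to which~\eqref{e:gap} applies and for which
\[
\|\gamma_1-w_1^i-w_2^i\|_*\le\delta,\qquad\phi(q')\psi(q'')\le\psi^0(q'')+\sum_{i=1}^k\phi^i(q')\psi^i(q'').
\]
Here $\psi^0\geq0$ is a fixed continuous function with $\int\psi^0d\nu'\le\delta$. Let $\Omega_i=\{\phi^i_{T/2}\psi^i_{-T/2}\ge\delta/k\}$. On $\Omega_i$ use the bound $|\ell_q(\gamma_1)|\le|\ell_q(w_1^i+w_2^i)|+\delta\mathcal N(q)$. By~\eqref{e:gap} we get $\PP(\bigcup\Omega_i)\le4\delta^2+o(1)$. Hence $\E[\phi_{T/2}\psi_{-T/2}]\le2\delta+4\delta^2+o(1)$, and $\delta$ was arbitrary.
\end{proof}

\subsection{Proof of Proposition~\ref{p:conc}}

1. Put $A=F+N$ and $\tilde A=S+N$. For small $h$ both take values in $[0,1]$, since $d$ is bounded on $\supp N$. Write
\[
\begin{aligned}
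\langle A^+f,\tilde A^-f\rangle={}&\langle(F'+N)^+f,(S'+N)^-f\rangle+\langle(F+N)^+f,(S-S')^-f\rangle\\
&+\langle(F-F')^+f,(S'+N)^-f\rangle.
\end{aligned}
\]
By part~1 of Lemma~\ref{l:calc}, \eqref{e:FS} and~\eqref{e:N}, shifting any of $F,F',S',N$ by a fixed time changes these terms by $\OO(\sqrt\varepsilon)+o(1)$. After such shifts, part~2 of Lemma~\ref{l:calc} and Lemma~\ref{l:shallow} apply to the first term, and Lemma~\ref{l:deep} to the other two. Taking $t$ large depending on $N$, we get $|\langle A^+f,\tilde A^-f\rangle|\le C\sqrt\varepsilon+o(1)$. Expanding the square and using $A^2\le A$, $\tilde A^2\le\tilde A$, we obtain
\[
\|f-A^+f-\tilde A^-f\|^2\le1-\E(A+\tilde A)+C\sqrt\varepsilon+o(1).
\]
On the other hand, \eqref{e:FS} and~\eqref{e:N} give
\[
\E(A+\tilde A)\ge1+(1-\nu(Z))+\E\min(F,S)-2\varepsilon-o(1).
\]
Since $\varepsilon$ is arbitrary, $\nu(Z)=1$. Then $\E N\to0$, and we conclude that
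\begin{equation}\label{e:equality}
\E\min(F,S)\to0,\qquad\|f-F^+f-S^-f\|\to0.
\end{equation}

\noindent 2. We next bound the depth. The function $\phi=\chi(d-T/2-2R)$ varies slowly on the scale $\beta=e^{-T/2-3R}$. So by~\eqref{e:stat}, $\|\phi(q)f\|^2=\E\phi^2+o(1)$. For the same reason we may replace $\phi(q)$ by $\phi(qn_u(x))$ in $\phi(q)F^+f$.

If $\phi(q')>0$, then at $q'a_{T/2}$ some sheet has $p^+\ge2R-1$ and $p^-\ge T$. At this point either $S=1$, or $d_E\in[T/2-R,T/2]$, or $d\ge T-4R$. Hence $\phi F_{T/2}\le\psi_{T/2}$, where $\psi$ has order $T-4R$ and $\E\psi\to0$ by~\eqref{e:equality} and Lemma~\ref{l:negl}. By Lemma~\ref{l:calc}, $\|\phi(q)F^+f\|\to0$. Reversing time, $\|\phi(q)S^-f\|\to0$. Now~\eqref{e:equality} gives $\E\phi^2\to0$. With Lemma~\ref{l:negl}(1) and~\eqref{e:R}, this proves~\eqref{e:conc}.

\noindent 3. By Lemma~\ref{l:shallow}, $\E[F'_{t_*}S'_{-t_*}]\to0$ if $R'\to\infty$ slowly enough. By~\eqref{e:stat} and~\eqref{e:conc}, $\E F'_{t_*}+\E S'_{-t_*}\to1$. Therefore $\E[(1-F'_{t_*})(1-S'_{-t_*})]\to0$. Since $S'\le1-F'+\min(F',S')$, and the same holds with $F'$ and $S'$ exchanged, \eqref{e:match} follows.\qed

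\section{Excluding periodic excursions}\label{s:end}

In this section we show that Proposition~\ref{p:conc} leads to a contradiction. Consider an excursion whose apex is at time $0$ and has height about $D$. Here is an outline.
\begin{itemize}
\item By~\eqref{e:match}, the second half $[0,D]$ is preceded at distance $T$ by second halves. This confines the Fourier transform of the state along the fast unstable horocycle to a small set. Expectations are then bounded by twisted horocycle integrals (\S\ref{s:twisted}).
\item These integrals are small for most positions along the fast stable horocycle (\S\ref{s:chirp}). The first half $[-D,0]$ is followed at distance $T$ by first halves, so this position is spread out.
\item As a result, the distribution of the trajectory stays invariant under $n_u(\sigma)$ slightly beyond time $D$. No first half can begin during that time, so the depth would have to become negative (\S\ref{s:final}).
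\end{itemize}

\subsection{Apexes of excursions}

Put $\eta=10^{-4}$. The variable $D$ ranges over the numbers $\frac T2(1+\eta/2)^{-k}$, $k\ge0$, which are at least $R^2/2$. Constants are independent of $D$. We have
\[
h\le e^{-4D},\qquad\sum_DD/T=\OO(1),\qquad\sum_De^{-cD}=o(1)\quad\text{for each }c>0.
\]
Define
\[
\Theta^D=\chi((1+3\eta)D-d)\,\max_E\prod_\pm\chi(p_E^\pm-D)\,\chi((1+3\eta)D-p_E^\pm).
\]
Its fast derivatives are $\OO(e^{3\eta D})$ and its slow derivatives are $\OO(e^{(1+3\eta)D})$. Where $\Theta^D>0$ we have $D-1\le d\le(1+3\eta)D+1$, so at each point only boundedly many $\Theta^D$ are nonzero.

Denote by $\E^{[t]}$ the expectation with widths $(e^{-T-2t},e^{-T-t})$, and put $\E^*=\E^{[T/4]}$. Along a given orbit we write $d(t)=d(qa_t)$.

\begin{lemm}\label{l:apex}
We have $\limsup_{h\to0}\sum_D\E^*\Theta^D>0$.
\end{lemm}

\begin{proof}
Let $\Theta=\sum_D\Theta^D$. By Lemma~\ref{l:widths} and~\eqref{e:shift}, $\E\Theta_t=\E^*\Theta+o(1)$ uniformly for $|t|\le0.42T$. So it suffices to show that, along a subsequence and with probability bounded below, $\Theta_t\ge1$ on a set of such $t$ of measure at least $cT$.

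Suppose that a sheet realizes $d(t)\in(0,\infty)$ at some time and that its tent has an apex. Then it also realizes $d$ at the apex, since a tent which is higher there is higher everywhere. If the height of the apex lies in $[R^2,(1+\eta)T/2]$, then it lies in $[(1+\eta)D,(1+2\eta)D]$ for some $D$, and $\Theta^D_t=1$ within $\eta D$ of the apex.

Next, $d(t)$ is $1$-Lipschitz. So if $\PP(d\ge bT)\to0$ for a fixed $b\le\frac12$, then~\eqref{e:stat}, applied on a finite grid of times, shows that with probability tending to $1$
\begin{equation}\label{e:dmax}
d(t)\le(1+\eta)bT\quad\text{for all }|t|\le0.41T.
\end{equation}
By~\eqref{e:conc} this holds for $b=\frac12$. If in addition $d(0)\ge T/10$, the sheet realizing $d(0)$ has its apex in $|t|\le0.41T$. This proves the claim when $\limsup\PP(d\ge T/10)>0$.

Otherwise~\eqref{e:dmax} holds with $b=\frac1{10}$. With probability tending to $1$ we also have $d(t)\ge R^2$ for at least half of the times $|t|\le T/4$. Each such time is within $2D$ of an apex as above, and that apex lies in $|t|\le0.36T$. The Vitali covering lemma finishes the proof.
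\end{proof}

By Lemma~\ref{l:negl} and~\eqref{e:conc} there is a function $0\le B\le1$ of order $T/2$, with $\E B\to0$, which equals $1$ wherever one of the following holds:
\begin{itemize}
\item $d\le R$, or $d\ge T/2-R$, or $F'=S'=1$;
\item some sheet has $R/2\le d_E\le T/4$ and $|p_E^+-p_E^-|\le3$.
\end{itemize}

\begin{lemm}\label{l:B}
Let $\Xi=\sum_D\Theta^D\frac1D\int_0^{1.1D}B_t\,dt$. Then $\E^*\Xi\to0$.
\end{lemm}

\begin{proof}
By Lemma~\ref{l:widths} and~\eqref{e:shift}, $\E^*\Xi_s=\E^*\Xi+o(1)$ for $0\le s\le T/20$. Also $\Xi_s$ is at most $C$ times the Hardy--Littlewood maximal function of $t\mapsto B_t1_{[0,0.6T]}(t)$, evaluated at $s$. The $L^2$ maximal inequality gives
\[
\frac1T\int_0^{T/20}\Xi_s\,ds\le C\Big(\frac1T\int_0^{0.6T}B_t\,dt\Big)^{1/2}.
\]
By~\eqref{e:stat}, $\E^*B_t\to0$ uniformly for $0\le t\le0.6T$.
\end{proof}

\subsection{Reduction to twisted integrals}\label{s:twisted}

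We first rewrite~\eqref{e:match} relative to an apex. Let $R_0=\lfloor R/2\rfloor$, and let $J_D$ be the set of multiples of $R_0$ in $[0,(0.9-\eta)D]$. For $j\in J_D$ put $t_j=D/10+j+R'-T$. Call $q$ \emph{$D$-good} if $S'(qa_{t_j})>0$ for all but at most $\eta\#J_D$ values of $j$.

\begin{lemm}\label{l:good}
We have $\sum_D\E^{[D/10-T/2]}\big[\Theta^D\,1_{\text{\rm not $D$-good}}\big]\to0$.
\end{lemm}

\begin{proof}
By Markov's inequality we may replace the indicator by the average over $j\in J_D$ of $1-S'_{t_j}$. Shift the $j$-th term in time by $D/10+j$. By~\eqref{e:shift} the total error is $\sum_Do(D/T)=o(1)$. For integers $i\ge0$ put
\[
\psi^i=(1-S'_{R'-T})\sum_D\frac1{\#J_D}\sum_{j\in J_D,\ j\ge i}\Theta^D_{-D/10-j}.
\]
After summation by parts, the quantity to be estimated becomes
\begin{equation}\label{e:abel}
\E^{[-T/2]}\psi^0+\sum_{1\le i\le0.45T}\big(\E^{[-T/2-i]}-\E^{[-T/2-i+1]}\big)\psi^i.
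\end{equation}
Suppose that $\Theta^D_{-D/10-j}(q)>0$. Then at $qa_{-R'}$ some sheet satisfies
\[
R\le p^+\le T/2-R,\qquad p^+\le p^-,\qquad2D-2\le p^++p^-\le2(1+3\eta)D+2.
\]
Each sheet does so for boundedly many $D$. Hence $0\le\psi^i\le CS'_{-R'}(1-S'_{R'-T})$. The first term of~\eqref{e:abel} therefore tends to $0$, by~\eqref{e:match} and~\eqref{e:shift}.

Consider either of the two widths $\br$ in the $i$-th term. We have $\|S'_{R'-T}\|_\br\le Ce^{-R'-i}$, and $\|\Theta^D_{-D/10-j}\|_\br\le Ce^{-cD}$ for $j\ge i$. By Lemma~\ref{l:widths}, this term is $\OO(e^{-R'-i}+\sum_{D\ge i}e^{-cD}+h^{0.005})$. These bounds sum to $o(1)$.
\end{proof}

For the rest of the paper put
\[
\alpha=e^{-2(1+30\eta)D},\quad\beta=e^{-D/5},\quad\rho=e^{-T/2-D/10},\qquad\E^u=\E_{\alpha,\rho},\quad\E^s=\E_{h/\alpha,\,h/\rho}.
\]
These depend on $D$ and satisfy~\eqref{e:adm}. Note that $\E_{\beta,\rho}=\E^{[D/10-T/2]}$ and
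\begin{equation}\label{e:sizes}
\alpha,\ h/\alpha\le e^{-1.99D},\qquad\rho,\ h/\rho\le e^{-1.1D}.
\end{equation}
Let $\vartheta(\sigma)=\chi(1-|\sigma|/(D\beta))$. For a function $\Psi$ on $\X$ define
\begin{align*}
\mathcal I\Psi(q)&=\min\Big(1,\ e^{D/100}\sup_{\xi\in\R}\Big|\frac1\beta\int\Psi(qn_u(\sigma))\,\vartheta(\sigma)\,e^{i\xi\sigma}d\sigma\Big|\Big),\\
\mathcal G_u\Psi(q)&=\int\gamma_\beta(\sigma')^2\,\mathcal I\Psi(qn_u(-\sigma'))\,d\sigma'.
\end{align*}
Define $\mathcal G_s$ in the same way using $n_s$.

\begin{lemm}\label{l:transfer}
Uniformly over families of continuous functions with $|\Psi^D|\le1$,
\[
\sum_D\big|\E^u[\Theta^D\Psi^D]\big|\le\sum_D\E^u[\Theta^D\,\mathcal G_u\Psi^D]+o(1).
\]
The same holds with $\E^s$ and $\mathcal G_s$.
\end{lemm}

\begin{proof}
1. Let $Y_q=\{|\tau|\le Dh/\alpha\colon qn_s(\tau)\text{ is $D$-good}\}$. We claim that
\begin{equation}\label{e:Y}
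|Y_q|\le e^{D/100}h/\beta.
\end{equation}
Take an interval of $\tau$'s of length $e^{2(t_j+R_0)}$, which is at most $h/\alpha$. The corresponding points $qn_s(\tau)a_{t_j+R_0}$ lie within bounded distance of each other. A sheet which makes $S'(qn_s(\tau)a_{t_j})$ positive has $d_E\ge0$ at time $t_j+R_0$, so only boundedly many sheets occur. By~\eqref{e:w}, each of them confines $\tau$ to an interval of length $\OO(e^{2t_j})$.

Now fix the set of $j$ for which $S'>0$, and go through them in decreasing order. Each one multiplies the total length of the remaining intervals by at most $Ce^{-2R_0}$. Since $\#J_D=o(D)$, summing over the choices of this set gives
\[
\beta|Y_q|/h\le e^{o(D)}\frac\beta\alpha\,e^{-2(1-\eta)(0.9-\eta)D}\le e^{64\eta D+o(D)},
\]
which proves~\eqref{e:Y}.

\noindent 2. Let $f_q\in L^2(\R)$ be as in part~2 of Lemma~\ref{l:fourier}; the remainder there is $\OO(e^{-cD})$. The function $\Theta^D$ changes by $\OO(e^{-cD})$ under $n_u(\sigma)$ for $|\sigma|\le D\beta$, and under $n_s(\tau)$ for $|\tau|\le Dh/\alpha$. The Gaussian tails beyond these ranges are smaller still. Hence
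\begin{equation}\label{e:unfold}
\E^u[\Theta^D\Psi^D]=\int\Theta^D(q)\int\Psi^D(qn_u(\sigma))\vartheta(\sigma)|f_q(\sigma)|^2\,d\sigma\,dq+\OO(e^{-cD}).
\end{equation}
Let $\tilde f_q=\mathcal F_h^{-1}1_{Y_q}\mathcal F_hf_q$. By Lemmas~\ref{l:fourier} and~\ref{l:good}, $\sum_D\int\Theta^D\|f_q-\tilde f_q\|^2dq\to0$. By Lemma~\ref{l:widths},
\[
\sum_D\int\Theta^D\|f_q\|^2dq=\sum_D\E\Theta^D+o(1)=\OO(1).
\]
So by Cauchy--Schwarz we may replace $f_q$ by $\tilde f_q$ in~\eqref{e:unfold}, with errors whose sum over $D$ is $o(1)$.

Expand $|\tilde f_q|^2$ by Fourier inversion and use $\|\mathcal F_h\tilde f_q\|_{L^1}^2\le|Y_q|\,\|f_q\|^2$. With~\eqref{e:Y} and the trivial bound, this gives
\[
\Big|\int\Psi^D(qn_u(\sigma))\vartheta(\sigma)|\tilde f_q(\sigma)|^2d\sigma\Big|\le\mathcal I\Psi^D(q)\,\|f_q\|^2.
\]
Finally, $\int\Theta^D\,\mathcal I\Psi^D\,\|f_q\|^2dq=\E^u[\Theta^D\mathcal G_u\Psi^D]+\OO(e^{-cD})$ by invariance of $dq$.

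\noindent 3. The statement for $\E^s$ follows by reversing time. This uses the second half of~\eqref{e:match} in Lemma~\ref{l:good}, and Lemma~\ref{l:fourier} with $(\alpha,\beta,\rho)$ replaced by $(h/\beta,h/\alpha,h/\rho)$.
\end{proof}

\subsection{Decay of twisted integrals}\label{s:chirp}

Let $\phi^D=F^{R,\,31\eta D}$. For $D\le t\le(1+20\eta)D$ put
\[
\Phi^{D,t}(q)=\phi^D(qa_t)-\phi^D(qa_tn_u(10)).
\]
On compact quotients of $\mathrm{SL}_2(\R)$, twisted horocycle integrals decay at every point by a result of Venkatesh~\cite{Ve}, which relies on effective equidistribution. We only need decay at most points of each stable horocycle, and this has a direct proof.

\begin{lemm}\label{l:chirp}
For $\Phi=\Phi^{D,t}$ we have $\sup\mathcal G_s\mathcal G_u\Phi\le Ce^{-D/20}$.
\end{lemm}

\begin{proof}
1. Put $b=3D\beta$ and $\epsilon=e^{-D/10}$. Fix $q$, and fix a translate $\tilde\vartheta$ of $\vartheta$ supported in $[-b,b]$. Define
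\[
I(\tau,\xi)=\frac1b\int\Phi(qn_s(\tau)n_u(\sigma))\,\tilde\vartheta(\sigma)\,e^{i\xi\sigma}d\sigma .
\]
It suffices to prove that
\begin{equation}\label{e:chirp}
\int_{-b}^b\sup_\xi|I(\tau,\xi)|\,d\tau\le C\epsilon b.
\end{equation}
Indeed, the range $|\sigma'|>D\beta$ contributes $\OO(e^{-D^2})$ to $\mathcal G_u\Phi$. So~\eqref{e:chirp} gives $\beta^{-1}\int_{-b}^b\mathcal G_u\Phi(qn_s(\tau))d\tau\le CD^2e^{D/100}\epsilon$ for all $q$, and then $\mathcal G_s\mathcal G_u\Phi\le CD^2e^{D/50}\epsilon$.

\noindent 2. Suppose that $|\tau|\le b$ and $|I(\tau,\xi)|\ge\epsilon$. Along $n_u$, the function $\Phi$ is the difference between a bounded function and its translate by $10e^{-2t}$. Hence $|I|\le Ce^{-2D}(|\xi|+1/b)$, and so
\[
|\xi|\ge c\,\epsilon e^{2D}.
\]
Since $X\Phi=\OO(1)$ and $V_s\Phi=\OO(e^{-2D})$, formula~\eqref{e:mobius} gives
\[
\Phi(qn_s(\tau)n_u(\sigma))=\Phi\big(qn_u(\tfrac\sigma{1+\sigma\tau})\big)+\OO(b^2).
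\]
Change variables and use $b^2=o(\epsilon)$. In $L^2([-b,b],d\sigma/b)$ we obtain
\[
|\langle e_{\tau,\xi},\Phi_0\rangle|\ge\epsilon/2,\qquad e_{\tau,\xi}(\sigma)=\tilde\vartheta(\sigma)\exp\Big(\frac{i\xi\sigma}{1-\sigma\tau}\Big),\qquad\Phi_0(\sigma)=\Phi(qn_u(\sigma)).
\]
The function $\Phi_0$ does not depend on $\tau$ or $\xi$.

\noindent 3. Take two such pairs $(\tau,\xi)$ and $(\tau',\xi')$ with $|\tau-\tau'|\ge e^{-D}$. The derivative of the difference of their phases is
\[
(1-\sigma\tau')^{-2}\bigg(\xi\Big(\frac{1-\sigma\tau'}{1-\sigma\tau}\Big)^2-\xi'\bigg).
\]
The second factor is monotone, with derivative comparable to $A:=|\xi||\tau-\tau'|\ge ce^{0.9D}$. So the whole expression is at least $c\sqrt A$ in absolute value outside an interval of length $A^{-1/2}$. It is a rational function of bounded degree, so it has boundedly many intervals of monotonicity. Integrating by parts outside the exceptional interval gives
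\[
|\langle e_{\tau,\xi},e_{\tau',\xi'}\rangle|\le Cb^{-1}A^{-1/2}\le Ce^{-D/4}=o(\epsilon^2).
\]

We finish with the Hal\'asz--Montgomery large values argument. Given $k$ such pairs with $e^{-D}$-separated values of $\tau$, choose unimodular $c_i$ to align the inner products with $\Phi_0$. Then
\[
k^2\epsilon^2\le C\Big\|\sum_ic_ie_{\tau_i,\xi_i}\Big\|^2\le Ck+o(k^2\epsilon^2),
\]
so $k\le C\epsilon^{-2}$. Thus $\sup_\xi|I(\tau,\xi)|\le\epsilon$ outside a set of measure $C\epsilon^{-2}e^{-D}\le C\epsilon b$. Since $I=\OO(1)$, \eqref{e:chirp} follows.
\end{proof}

\begin{prop}\label{p:key}
We have $\displaystyle\sum_D\ \sup_{D\le t\le(1+20\eta)D}\big|\E^*[\Theta^D\Phi^{D,t}]\big|\to0$.
\end{prop}

\begin{proof}
For each $D$ choose any $t$ in this range, and write $\Phi=\Phi^{D,t}$. Since $\phi^D$ has order $31\eta D$,
\[
V_u\Phi=\OO(e^{2t}),\qquad W_u\Phi=\OO(e^{1.01D}),\qquad X\Phi,\ V_s\Phi,\ W_s\Phi=\OO(1).
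\]
We have $\alpha e^{2t}\le e^{-20\eta D}$. So Lemma~\ref{l:widths} and~\eqref{e:sizes} give $\E^*[\Theta^D\Phi]=\E^u[\Theta^D\Phi]+\OO(e^{-cD})$.

The Gaussian average in the definition of $\mathcal G_u$ gives $V_u\mathcal G_u\Phi=\OO(1/\beta)$. By~\eqref{e:Ad},
\[
V_s\mathcal G_u\Phi=\OO(D^3e^{D/100}\beta^2e^{2t})=\OO(e^{1.7D}),\qquad W_u\mathcal G_u\Phi,\ W_s\mathcal G_u\Phi=\OO(e^{1.05D}).
\]
So Lemma~\ref{l:widths} and~\eqref{e:sizes} also give $\E^u[\Theta^D\mathcal G_u\Phi]=\E^s[\Theta^D\mathcal G_u\Phi]+\OO(e^{-cD})$. Applying Lemma~\ref{l:transfer} twice, we get
\[
\sum_D|\E^*[\Theta^D\Phi]|\le\sum_D\E^s[\Theta^D\mathcal G_u\Phi]+o(1)\le\sum_D\E^s[\Theta^D\mathcal G_s\mathcal G_u\Phi]+o(1).
\]
The right-hand side tends to $0$ by Lemma~\ref{l:chirp}.
\end{proof}

\subsection{End of the proof}\label{s:final}

We claim that wherever $\Theta^D>0$,
\begin{equation}\label{e:final}
3\eta\le\frac1D\int_D^{(1+20\eta)D}\Phi^{D,t}\,dt+\frac{46}D\int_0^{1.1D}B_t\,dt.
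\end{equation}
Since $|\Phi^{D,t}|\le1$, we may assume that $\int_0^{1.1D}B_t\,dt\le\eta D/2$.

For $2\eta D\le t\le(1-\eta)D$, the sheet which makes $\Theta^D$ positive satisfies $R\le p^+\le p^-$ at $qa_t$. If also $B_t<1$, then $R<d(t)<T/2-R$, so $S'_t=1$ and hence $F'_t<1$. Thus no deepest sheet is rising, and $\dot d(t)=-1$ for almost every such $t$. As $d$ is $1$-Lipschitz and $d(0)\le(1+3\eta)D+1$,
\[
d(D)\le d(0)-D+2\big(3\eta D+\tfrac12\eta D\big)\le11\eta D.
\]
So $d\le31\eta D$ on $[D,(1+20\eta)D]$. On this interval a rising deepest sheet forces $B_t=1$ or $\phi^D_t=1$, and $d(t)=0$ forces $B_t=1$. Hence $\dot d\le-1+2B_t+2\phi^D_t$ almost everywhere. Integrating and using $d\ge0$, we find
\[
\int_D^{(1+20\eta)D}\phi^D_t\,dt\ge4\eta D.
\]
On the other hand, if $\phi^D(q'n_u(10))>0$, then by~\eqref{e:w} some sheet has $7\le|w^+|/|w^-|\le13$ and $R/2\le d_E\le T/4$ at $q'$. So $\phi^D(q'n_u(10))\le B(q')$, and therefore $\Phi^{D,t}\ge\phi^D_t-B_t$. This proves~\eqref{e:final}.

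Multiply~\eqref{e:final} by $\Theta^D$, apply $\E^*$, and sum over $D$. By Proposition~\ref{p:key} and Lemma~\ref{l:B}, the right-hand side tends to $0$. By Lemma~\ref{l:apex}, the left-hand side does not. This contradiction proves Theorem~\ref{t:esti}, and with it Theorem~\ref{t:meas}.\qed

\begin{thebibliography}{ADM25}

\bibitem[ADM25]{ADM} J.~Athreya, S.~Dyatlov, and N.~Miller, \emph{Semiclassical measures for complex hyperbolic quotients}, Geom. Funct. Anal. (2025); arXiv:2402.06477.

\bibitem[BD18]{BD} J.~Bourgain and S.~Dyatlov, \emph{Spectral gaps without the pressure condition}, Ann. of Math. \textbf{187} (2018), 825--867.

\bibitem[Co25]{Co} A.~Cohen, \emph{Fractal uncertainty in higher dimensions}, Ann. of Math. \textbf{202} (2025), 265--307.

\bibitem[CD26]{CD} A.~Cohen and S.~Dyatlov, \emph{Nonlinear uncertainty principle}, arXiv:2610.37549.

\bibitem[CLT26]{CLT} A.~Cohen, Z.~Li, and Z.~Tao, \emph{Escape of mass for finite-area hyperbolic surfaces}, arXiv:2610.37573.

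\bibitem[DM93]{DM} S.~G.~Dani and G.~A.~Margulis, \emph{Limit distributions of orbits of unipotent flows and values of quadratic forms}, Adv. Soviet Math. \textbf{16} (1993), 91--137.

\bibitem[DJ\'e24]{DJe} S.~Dyatlov and M.~J\'ez\'equel, \emph{Semiclassical measures for higher-dimensional quantum cat maps}, Ann. Henri Poincar\'e \textbf{25} (2024).

\bibitem[DJ18]{DJ} S.~Dyatlov and L.~Jin, \emph{Semiclassical measures on hyperbolic surfaces have full support}, Acta Math. \textbf{220} (2018), 297--339.

\bibitem[DJN22]{DJN} S.~Dyatlov, L.~Jin, and S.~Nonnenmacher, \emph{Control of eigenfunctions on surfaces of variable curvature}, J. Amer. Math. Soc. \textbf{35} (2022), 361--465.

\bibitem[Ke10]{Ke} D.~Kelmer, \emph{Arithmetic quantum unique ergodicity for symplectic linear maps of the multidimensional torus}, Ann. of Math. \textbf{171} (2010), 815--879.

\bibitem[Ki24]{Ki} E.~Kim, \emph{Characterizing the support of semiclassical measures for higher-dimensional cat maps}, preprint, 2024.

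\bibitem[KM25]{KM} E.~Kim and N.~Miller, \emph{Semiclassical measures on hyperbolic manifolds}, arXiv:2503.01528.

\bibitem[Ko88]{Ko} P.~Koosis, \emph{The logarithmic integral I}, Cambridge University Press, 1988.

\bibitem[MS95]{MS} S.~Mozes and N.~Shah, \emph{On the space of ergodic invariant measures of unipotent flows}, Ergodic Theory Dynam. Systems \textbf{15} (1995), 149--159.

\bibitem[NV21]{NV} P.~Nelson and A.~Venkatesh, \emph{The orbit method and analysis of automorphic forms}, Acta Math. \textbf{226} (2021), 1--209.

\bibitem[Ra91]{Ra} M.~Ratner, \emph{Raghunathan's topological conjecture and distributions of unipotent flows}, Duke Math. J. \textbf{63} (1991), 235--280.

\bibitem[RS94]{RS} Z.~Rudnick and P.~Sarnak, \emph{The behaviour of eigenstates of arithmetic hyperbolic manifolds}, Comm. Math. Phys. \textbf{161} (1994), 195--213.

\bibitem[SV07]{SV} L.~Silberman and A.~Venkatesh, \emph{On quantum unique ergodicity for locally symmetric spaces}, Geom. Funct. Anal. \textbf{17} (2007), 960--998.

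\bibitem[Ve10]{Ve} A.~Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. \textbf{172} (2010), 989--1094.

\bibitem[Ze87]{Ze} S.~Zelditch, \emph{Uniform distribution of eigenfunctions on compact hyperbolic surfaces}, Duke Math. J. \textbf{55} (1987), 919--941.

\bibitem[Zw12]{Zw} M.~Zworski, \emph{Semiclassical analysis}, American Mathematical Society, 2012.

\end{thebibliography}

\end{document}
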